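\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\X}{\mathcal{X}}

\begin{document}

\title{Bicorns and the rank of $3$--manifolds of large Heegaard distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We use bicorn curves to turn a Heegaard splitting of large distance into a uniformly hyperbolic graph acted on by the fundamental group. It follows that, for a universal constant $C$, a closed $3$--manifold with a splitting of genus $g$ and distance at least $Cg^2\log g$ has fundamental group of rank $g$. In fact, all subgroups with fewer than $g$ generators are free.
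\end{abstract}

\section{Introduction}

The \emph{distance} of a Heegaard splitting $M=V\cup_SW$ of a closed oriented $3$--manifold is the distance, in the curve graph of $S$, between the curves bounding discs in $V$ and those bounding discs in $W$. It was introduced by Hempel \cite{He}, and it measures how faithfully the splitting reflects the topology of $M$. For example, Scharlemann and Tomova showed that a splitting of genus $g$ and distance greater than $2g$ has the least possible genus \cite{ST}. We prove an algebraic counterpart:

\begin{theorem}
\label{thm:rank}
There is a universal constant $C$ such that if $M$ has a Heegaard splitting of genus $g\geq2$ and distance at least $Cg^2\log g$, then $\pi_1M$ has rank $g$.
\end{theorem}

The \emph{rank} of a group is the least number of its generators. Nothing is assumed about the injectivity radius of $M$ or the form of the gluing map. In particular, by Maher's theorem on the growth of distance \cite{Mah}, a random manifold of Dunfield and Thurston \cite{DT} has rank equal to its genus with probability tending to $1$.

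Waldhausen asked whether rank and Heegaard genus always agree. Boileau and Zieschang found Seifert fibred counterexamples \cite{BZ}, and Li found hyperbolic ones \cite{Li}. In the positive direction, Namazi and Souto proved equality when the gluing map is a high power of a generic pseudo-Anosov map \cite{NS}, the power depending on the map. Biringer and Souto studied rank under a lower bound on the injectivity radius \cite{BS2}. Extending \cite{So}, they also showed that a mapping torus has rank $2g+1$ if its monodromy has large translation distance in the curve graph \cite{BS1}. To our knowledge, the corresponding question for Heegaard splittings was open in every genus $g\geq3$.

Our argument is combinatorial, and its two tools come from the work of Hensel, Przytycki and Webb on unicorn paths \cite{HPW}. The first is surgery with one subarc of each of two curves, in the closed form called a \emph{bicorn} by Przytycki and Sisto \cite{PS}. Bicorns of two meridians convert distance into a long sequence of scales (Section~\ref{sec:scales}). They also show that a subgroup of $\pi_1V$ of rank less than $g$ can climb only a few scales above its generators (Section~\ref{sec:cover}). The second tool is to obtain uniform hyperbolicity from explicit paths forming slim triangles. We do this for each handlebody (Section~\ref{sec:handlebody}) and then glue (Section~\ref{sec:glue}). Finally, we shorten carrier graphs (Section~\ref{sec:free}), in the manner of \cite{AO,KW,So}. This yields a stronger statement:

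\begin{theorem}
\label{thm:free}
There is a universal constant $C$ with the following property. If $1\leq r<g$ and $M$ has a Heegaard splitting of genus $g$ and distance at least $Cr^2\log g$, then every subgroup of $\pi_1M$ generated by $r$ elements is free.
\end{theorem}

\section{Preliminaries}

Let $M=V\cup_SW$ have genus $g\geq 2$ and distance $d\geq3$. Put $G=\pi_1M$ and $F=\pi_1V$. We write $\iota$ for the geometric intersection number. Intersecting curves $c,c'$ are at distance at most $2+2\log_2\iota(c,c')$ in the curve graph \cite[Lem 2.1]{He}.

A \emph{meridian} of a handlebody is an essential simple closed curve on its boundary that bounds a disc in it. Choose meridians $a$ of $V$ and $b$ of $W$ so that
$$n=\iota(a,b)\quad\text{is as small as possible,}$$
and realise them as geodesics of a hyperbolic metric on $S$. The points of $a\cap b$ are called \emph{vertices}. Subarcs of $a$ between vertices are \emph{vertical segments}, and subarcs of $b$ between vertices are \emph{horizontal segments}. We use the same words in covers of $S$.

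Since $d\geq3$, the graph $a\cup b$ cuts $S$ into polygons. Those with four sides are \emph{squares}, and the others are \emph{singular}. By Euler characteristic, singular polygons exist and have at most $12g-12$ vertical sides in total.

The \emph{width} of a path $\gamma$ is the number of components of $\gamma^{-1}(a)$, and its \emph{height} is the number of components of $\gamma^{-1}(b)$. Thus a horizontal segment with $k$ vertices has width $k$ and height $1$. Both numbers are subadditive, and a geodesic minimises both in its homotopy class relative to the endpoints. For a loop $c$ they bound $\iota(c,a)$ and $\iota(c,b)$ from above.

A \emph{rectangle} in a cover of $S$ is a disc bounded by two horizontal and two vertical segments. As there are no bigons, it is a grid of squares. Its width is that of a horizontal side, and its height is that of a vertical side.

A graph is \emph{$\delta$--hyperbolic} if its geodesic triangles are $\delta$--slim. We call a quantity \emph{bounded} if it is at most a universal constant.

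\section{Bicorns and scales}
\label{sec:scales}

Fix integers $K\geq1000g$ and $N\geq3$, to be specified in Section~\ref{sec:free}.

\begin{defin}
Let $J\subset S$ be an embedded horizontal segment with $k\geq2$ vertices. These divide $a$ into $k$ vertical segments, the \emph{gaps} of $J$. The \emph{bicorn} of a gap $I$ is the simple closed curve $\beta$ formed by $I$ and the subsegment of $J$ with the same endpoints. It is essential, $\iota(\beta,a)\leq k$, and $\iota(\beta,b)$ is at most the number of edges of $I$. Gaps and bicorns of a vertical segment are defined symmetrically.

For real $2\leq u\leq n/2$, let $\Theta(u)$ be the set of essential simple closed curves $c$ with $\iota(c,a)\leq Ku$ and $\iota(c,b)\leq Kn/u$.
\end{defin}

Sets of this kind were studied by Bowditch \cite{Bo1}. Bicorns bound their diameter by averaging.

\begin{lemma}
\label{lem:theta}
The set $\Theta(u)$ has diameter at most $B=6\log_2K$, and it meets $\Theta(u')$ for $u\leq u'\leq Ku$.
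\end{lemma}

\begin{proof}
Put $c,c'\in\Theta(u)$ in minimal position with $a$ and $b$. Among the $n$ horizontal segments with $\lceil u\rceil$ vertices, some $J$ meets $c\cup c'$ at most $2K$ times. Some gap of $J$ also meets $c\cup c'$ at most $2K$ times. Its bicorn meets each of $c,c'$ at most $4K$ times, which bounds the diameter. The bicorn of the shortest gap of $J$ lies in all the sets $\Theta(u')$.
\end{proof}

\begin{prop}
\label{prop:scales}
If $d\geq120N\log_2K$, then there are integers $x_0,\ldots,x_N$ and $y_0,\ldots,y_N$ in $[K,n/K]$ with the following properties.
\begin{enumerate}
\item[(i)] $x_{i+1}\geq Kx_i$ and $y_i\geq Ky_{i+1}$.
\item[(ii)] A loop $c$ in $S$ with $\iota(c,a)\leq Kx_i$ and $\iota(c,b)\leq Ky_i$ is null-homotopic.
\item[(iii)] An essential simple closed curve disjoint from a horizontal segment of width $x_{i+1}$ meets $a$ more than $Kx_i$ times. One disjoint from a vertical segment of height $y_i$ meets $b$ more than $Ky_{i+1}$ times.
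\item[(iv)] No rectangle has width at least $x_{i+1}$ and height at least $y_i$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $a\in\Theta(2)$ and $b\in\Theta(\lfloor n/2\rfloor)$. For $-1\leq k\leq4N+2$, let $u_k$ be the least integer $u$ for which $\Theta(u)$ is at distance at least $(k+1)(2B+3)$ from $a$. By Lemma~\ref{lem:theta} these integers exist, the sets $\Theta(u_k)$ are pairwise at distance at least $3$, and $u_{k+1}>Ku_k$. Put
$$x_i=u_{4i},\qquad y_i=\lfloor n/u_{4i+1}\rfloor.$$
These lie in $[K,n/K]$ and satisfy (i). If the loop in (ii) were essential, its geodesic representative would contain an essential simple subloop. That subloop would lie in both $\Theta(u_{4i})$ and $\Theta(u_{4i+1})$, which is impossible.

We claim that an essential simple closed curve $c$ disjoint from a horizontal segment $J$ of width at least $u_{k+1}$ meets $a$ at least $u_k/2$ times. Suppose not. For $u\in\{u_k,u_{k+1}\}$, take a subsegment of $J$ with $\lceil u\rceil$ vertices. Fewer than half of its gaps meet $c$, and fewer than half have more than $2n/u$ edges. Any remaining gap gives a bicorn in $\Theta(u)$ disjoint from $c$. So $\Theta(u_k)$ and $\Theta(u_{k+1})$ are at distance at most $2$, a contradiction. The same argument applies with $a,b$ exchanged and $n/u$ in place of $u$. This gives (iii).

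Suppose that there is a rectangle as in (iv). Let $I\subset S$ be the projection of $y_i-2$ consecutive interior vertices, with the edges between them, on a middle vertical segment of the rectangle. The shortest gap of $I$ has at most $4u_{4i+1}$ edges. Let $\beta$ be its bicorn. Let $J$ be a horizontal segment of width $u_{4i+3}$ containing a side of a singular polygon. If $J$ missed $I$, it would lie in a longer gap and so would miss $\beta$, contrary to the claim for $k=4i+2$. Hence $J$ meets $I$, and it lifts into the interior of the rectangle. But the rectangle contains only squares.
\end{proof}

From now on we assume $d\geq120N\log_2K$ and use only the listed properties of $x_i,y_i$. They are invariant under exchanging $(V,a,x_i)$ with $(W,b,y_{N-i})$. Thus everything we prove for $V$ has a counterpart for $W$.

\section{The planar cover}
\label{sec:cover}

Let $\Sigma$ be the boundary of the universal cover of $V$. It is a planar cover of $S$ with deck group $F$. The components of the preimage of $a$ are called \emph{circles}. Each circle maps homeomorphically to $a$ and separates $\Sigma$, and $F$ permutes the circles freely and transitively.

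Let $T$ be the bipartite tree whose vertices are the circles and the components of their complement. A subtree \emph{carries} a horizontal segment in $\Sigma$ if it contains all the circles met by that segment.

The minimality of $n$ enters through the next lemma. Its proof is the exchange argument familiar from the planarity theorem \cite{Mas}.

\begin{lemma}
\label{lem:min}
A loop in $\Sigma$ of height less than $n$ is null-homotopic.
\end{lemma}

\begin{proof}
Order arcs and loops lexicographically by the number of crossings with lifts of $b$, and then by length. A crossing at an endpoint counts as $\frac12$. Let $c$ be a least closed geodesic in $\Sigma$. It is simple, since otherwise a subloop would give a smaller one.

Suppose that $c$ crosses a translate $c'$. By planarity they cross at two points, which divide each of them into two arcs. The smaller arc of $c$ and the smaller arc of $c'$ form an essential loop with corners that is no larger than $c$. Straightening it contradicts minimality.

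Thus $c$ covers a simple closed curve $c_0\subset S$. As $F$ is torsion-free, $c_0$ is trivial in $V$, so it is a meridian by Dehn's lemma. Hence $c$ has at least $\iota(c_0,b)\geq n$ crossings.
\end{proof}

\begin{lemma}
\label{lem:parallel}
\begin{enumerate}
\item[(a)] A geodesic segment in $\Sigma$ of height at most $n/4$ lies in a circle or meets each circle at most once.
\item[(b)] Two distinct horizontal segments joining the same two distinct circles are opposite sides of a rectangle.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise a subsegment and an arc of a circle form an essential loop of height at most $n/4+n/2+1<n$.

(b) Embed $\Sigma$ in the sphere. By (a), the two segments cut the annulus between the two circles into two quadrilaterals. Push the boundary of each quadrilateral slightly into it. The two resulting loops have total height $2(n-2)$, so one of them bounds a disc in $\Sigma$. That disc contains neither circle, so it lies in the corresponding quadrilateral, which is therefore a rectangle.
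\end{proof}

Paths of small height are followed by a few horizontal segments.

\begin{lemma}
\label{lem:runs}
Let $\gamma$ be a geodesic segment in $\Sigma$ of width at most $x_i$ and height at most $y_i$. The circles met by $\gamma$ can be divided into at most $12g$ runs of consecutive circles, each run being crossed by one horizontal segment. On each circle of the run, this segment is within $y_i+1$ edges of $\gamma$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ crosses distinct circles at successive points $q_1,\ldots,q_k$. Call $q_s$ \emph{blocked} if its circle contains a side of a singular polygon within $3y_i$ edges of $q_s$.

Suppose that $q_s$ and $q_t$ are blocked by lifts of the same edge of $a$. The subpath of $\gamma$ between them, extended vertically at both ends, projects to a loop in $S$. This loop is null-homotopic by Proposition~\ref{prop:scales}(ii), so $q_s$ and $q_t$ lie on one circle and $s=t$. Hence at most $12g-12$ points are blocked.

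End a run at each blocked point. If $q_s$ is not blocked, then $\gamma$ leaves it through a stack of squares extending $3y_i$ edges up and down. It can exit this stack only through the opposite vertical side. So the lift of $b$ through a vertex next to the first point of a run follows $\gamma$ to the end of the run. Their vertical distance grows only when $\gamma$ crosses a lift of $b$.
\end{proof}

We now come to the only place where the hypothesis $r<g$ is used.

\begin{prop}
\label{prop:escape}
Let $H<F$ be generated by $r$ elements, where $1\leq r<g$, and let $j+51r\leq N$. Let $T_0\subset T$ be a subtree that is the union of the $H$--translates of at most $3r$ segments of $T$. Suppose that none of these segments carries a horizontal segment of width $x_j$. Then $T_0$ carries no horizontal segment of width $x_{j+51r}$.
\end{prop}

A \emph{placement} of a horizontal segment $J\subset S$ is an $H$--orbit of lifts of $J$ carried by $T_0$. A lift of $J$ is determined by the circle containing any one of its vertices. So distinct placements restrict to distinct placements of each subsegment. Let $m_i$ be the largest number of placements of a segment of width $x_i$. Then $m_{i+1}\leq m_i$, and we first bound these numbers.

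\begin{sublemma}
\label{sub:mult}
We have $m_{j+3}\leq48r$.
\end{sublemma}

\begin{proof}
Mark the vertices of $T_0$ that have valence other than $2$, or have nontrivial stabiliser in $H$, or are translates of endpoints of the given segments. They cut $T_0$ into \emph{branches}, each contained in a translate of a given segment. Edge stabilisers are trivial. So by Grushko's theorem $T_0/H$ has first Betti number at most $r$, and at most $r$ of its vertices have nontrivial groups. Hence all but $7r$ of its marked vertices have valence at least $3$. By Euler characteristic there are at most $24r$ orbits of branches.

Let $J$ have width $x_{j+3}$. Label each edge of $J$ by the $F$--orbit of the ordered pair of circles joined by its lift. This defines a word. Let $J_0$ be $J$ with $x_j$ edges removed at each end.

The word of $J_0$ has no period $p\leq x_j$. Otherwise some $f\in F-\{1\}$ shifts the circles met by a lift $\tilde J_0$ by $p$ places. Then $\tilde J_0$ and $f\tilde J_0$ cross at least $x_{j+2}$ common circles. By Lemma~\ref{lem:parallel}(b) and Proposition~\ref{prop:scales}(iv), on each of these circles they are joined by a vertical segment of height less than $y_{j+1}$. So $f$ is represented by a loop made of $p$ horizontal edges and such a vertical segment. This contradicts Proposition~\ref{prop:scales}(ii).

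The critical factorisation theorem \cite[Ch 8]{Lo} says that the least period of a word equals its least local period at some position. Hence there is a vertex $z$ of $J_0$ at which the word of $J$ has no centred repetition $ww$ with $1\leq|w|\leq x_j$.

To a placement of $J$ assign the orbit of the oriented branch along which it leaves the circle of $z$. The lift runs over that whole branch, since branches carry no horizontal segment of width $x_j$. Suppose that two distinct placements give the same orbit. After a translation, they put $z$ on two distinct circles of one oriented branch, fewer than $x_j$ circles apart. One placement reads the word between these circles just after $z$, and the other reads it just before $z$. This is a centred repetition. So the assignment is injective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
Suppose that $m_{j+51r}>0$. By Sublemma~\ref{sub:mult} there is $i$ with $m_i=m_{i+1}=m>0$. Let $J\subset S$ have width $x_{i+1}$ and $m$ placements. By Proposition~\ref{prop:scales}(iii), all components of $S-(J\cup a)$ are discs.

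Fix a side of $a$. Starting from a gap of $J$ on that side, walk across the components of $S-(J\cup a)$ for as long as they are quadrilaterals with two gaps as sides. Call the gap \emph{good} if the walk lasts for $x_i$ steps, and \emph{bad} otherwise. At most $12g$ sides of gaps stop a walk: at most $12g-12$ because of components with more than four sides, by Euler characteristic, and at most $6$ because of the ends of $J$. A walk can be retraced uniquely. So there are at most $12gx_i\leq Kx_i$ bad gaps.

Since $r<g$, there is a nonzero homomorphism $\phi\colon F\to\mathbb Z$ vanishing on $H$. We claim that $\phi$ vanishes on the bicorn of each good gap. Fix a circle $\alpha$, and give the circle $f\alpha$ the label $\phi(f)$. Labels are $H$--invariant.

The ends $z,z'$ of a good gap are initial points of two subsegments of $J$ of width $x_i$. Lifts of these subsegments that start on a common circle cross the same circles. Thus their placements start at the same set of $H$--orbits of circles. This set has at most $m_i=m$ elements, so it is exactly the set given by the $m$ placements of $J$ at $z$, and also the one given by them at $z'$.

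The $m$ placements of $J$ are represented by translates of a single lift $\tilde J$. Summing the labels over them, we see that the circles of $\tilde J$ at $z$ and at $z'$ have equal labels. The difference of these labels is the value of $\phi$ on the bicorn, which proves the claim.

Regard $\phi$ as a nonzero class in $H^1(S;\mathbb Z)$. By the claim, it vanishes on the union of $J$ and the good gaps. So its Poincar\'e dual is a cycle in the graph dual to $J\cup a$ that crosses only bad gaps. This cycle contains an essential simple closed curve. The curve misses $J$ and meets $a$ at most $Kx_i$ times, contradicting Proposition~\ref{prop:scales}(iii).
\end{proof}

\section{Handlebody graphs are hyperbolic}
\label{sec:handlebody}

\begin{defin}
Let $Y$ be the graph with vertices $(p,i)$, where $p\in a\cap b$ and $0\leq i\leq N$. We call $i$ the \emph{level}. Join $(p,i)$ to $(p,i+1)$. Join $(p,i)$ to $(p',i)$ by one edge for each geodesic segment in $S$ from $p$ to $p'$ of width at most $x_i$ and height at most $y_i$. At level $0$ we drop the bound on height, and at level $N$ we drop the bound on width.

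There is an obvious map $Y\to S$. Each level contains a copy of $a\cup b$, so its fundamental group surjects onto $\pi_1S$. In the cover of $Y$ corresponding to the kernel of $\pi_1Y\to F$, let $\X_V$ be the subgraph spanned by the levels $0,\ldots,N-1$. Its vertices are pairs $(p,i)$ with $p$ a vertex of $\Sigma$. Define $\X_W$ symmetrically, with levels $1,\ldots,N$.
\end{defin}

\begin{prop}
\label{prop:handlebody}
There is a universal $\delta$ such that $\X_V$ is $\delta$--hyperbolic. Moreover, let $\gamma$ be a geodesic of $\X_V$ from $(p,j)$ to $(p',j')$, let $\sigma\subset T$ be the segment joining the circles of $p$ and $p'$, and let $1\leq l\leq N-2$.
\begin{enumerate}
\item[(a)] If $\sigma$ carries a horizontal segment of width $x_{l+1}$, then $\gamma$ contains a vertex of level at least $l-\delta$.
\item[(b)] If $j,j'\leq l$ and $\sigma$ carries no horizontal segment of width $x_l$, then all levels on $\gamma$ are at most $l+\delta$.
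\end{enumerate}
\end{prop}

To prove this we guess the geodesics. Say that a vertex of $\Sigma$ is \emph{near} a path if it is a corner of a polygon meeting that path.

\begin{rem}
\label{rem:small}
Suppose that a path in $\Sigma$ has width at most $2x_i$ and, if $i\geq1$, height at most $2y_i$. If $p,p'$ are near it, then $(p,i)$ and $(p',i)$ are at bounded distance. Indeed, cut the path into a bounded number of pieces satisfying these bounds with $\frac12$ in place of $2$, move the cut points to vertices, and straighten.
\end{rem}

\begin{defin}
For each vertex $A=(p,j)$ of $\X_V$, attach a ray to $T$ at the circle through $p$. Call the resulting tree $\hat T$. A vertex of $T$ \emph{stands for} the corresponding subset of $\Sigma$, and each new vertex on the ray of $A$ stands for the point $p$.

Let $1\leq i\leq N-1$. A segment $\sigma\subset\hat T$ is \emph{$i$--flat} if it uses only rays of vertices of level at least $i$, and the sets for which its endpoints stand are joined by a geodesic of height at most $y_i$. Such a geodesic is a \emph{witness}. By Lemma~\ref{lem:parallel}(a) it has width at most $|\sigma|/2+1$. Every segment is \emph{$0$--flat}, with any path of at most that width between the two sets as a witness.

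If $\sigma$ is $i$--flat and $|\sigma|\leq2x_i$, an \emph{$i$--anchor} of $\sigma$ is a vertex $(p,i)$ with $p$ near a witness.
\end{defin}

A witness meets every set for which a vertex of $\sigma$ stands. Thus subsegments of an $i$--flat segment are $i'$--flat for all $i'\leq i$.

\begin{lemma}
\label{lem:overlap}
Let $\sigma$ be $i$--flat and $\sigma'$ be $i'$--flat, with $|\sigma|\leq2x_i$ and $|\sigma'|\leq2x_{i'}$. Let $0\leq l\leq\min(i,i')$. Suppose that $\sigma\cap\sigma'$ is nonempty and, if $l\geq3$, has length at least $x_l$. Then any $i$--anchor of $\sigma$ and $i'$--anchor of $\sigma'$ are at distance at most $i+i'-2l$ plus a bounded amount. If $l\geq3$, then every segment in $\sigma\cup\sigma'$ is $(l-3)$--flat.
\end{lemma}

\begin{proof}
Choose witnesses $\gamma,\gamma'$. If $l\leq2$, we join them inside the set for which a common vertex stands, and apply Remark~\ref{rem:small} at levels $i$, $0$ and $i'$.

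Let $l\geq3$. If $\sigma\cap\sigma'$ contains a vertex outside $T$, then $\gamma$ and $\gamma'$ share a point. Otherwise, apply Lemma~\ref{lem:runs} to their subpaths over a common segment of length $x_l$. Since $K\geq1000g$, we find $x_{l-1}$ consecutive circles lying in a single run of each. By Lemma~\ref{lem:parallel}(b) and Proposition~\ref{prop:scales}(iv), the two horizontal segments crossing these circles coincide or bound a rectangle of height less than $y_{l-2}$.

In all cases $\gamma$ and $\gamma'$ are joined by a vertical path of height at most $2y_{l-2}$. Remark~\ref{rem:small} at levels $i$, $l-2$ and $i'$ bounds the distance between the anchors. The last assertion holds since $2y_l+2y_{l-2}\leq y_{l-3}$.
\end{proof}

\begin{defin}
For distinct vertices $A,B$ of $\X_V$, let $\ell_{AB}$ be the line in $\hat T$ containing their rays. For a vertex $s\in\ell_{AB}$, the \emph{window} $\omega_{AB}(s,i)$ is the subsegment of radius $x_i$ centred at $s$. Let $\eta_{AB}(s)$ be the largest $i\leq N-1$ for which this window is $i$--flat. Let $\mathcal L(A,B)$ consist of the $i$--anchors of $\omega_{AB}(s,i)$, for all $s$ and $i=\eta_{AB}(s)$.
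\end{defin}

Since $2x_{i-1}\leq x_i$, comparing windows gives
\begin{equation}
\label{eq:lip}
\eta_{AB}(s)\geq i\geq1\ \text{ and }\ |s,s'|\leq x_{i-1}\quad\Longrightarrow\quad\eta_{AB}(s')\geq i-1.
\end{equation}
The sets $\mathcal L(A,B)$ form slim triangles:

\begin{lemma}
\label{lem:slim}
For distinct vertices $A,B,E$, the set $\mathcal L(A,B)$ lies in a bounded neighbourhood of $\mathcal L(A,E)\cup\mathcal L(B,E)$.
\end{lemma}

\begin{proof}
The three lines form a tripod with centre $o\in T$ and three infinite legs. By symmetry, consider $s$ on the leg of $A$. Put $i=\eta_{AB}(s)$ and $\omega=\omega_{AB}(s,i)$. Let $s'$ be at distance $x_{i-1}$ from $s$ in the direction of $A$, where $x_{-1}=0$. The segment of radius $x_{i-1}$ about $s'$ lies in $\omega$ and in the leg of $A$. Hence $\eta_{AE}(s')\geq i-1$. If $\eta_{AE}(s')\leq i+9$, then Lemma~\ref{lem:overlap} with $l=\max(i-1,0)$ finishes the proof.

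Otherwise $\omega'=\omega_{AE}(s',i+10)$ is $(i+10)$--flat. The window $\omega_{AB}(s,i+1)$ is not $(i+1)$--flat, so it is not contained in $\omega'$. It must therefore leave the leg of $A$, and $|s,o|<x_{i+1}$. It follows that $\omega'\supset\omega_{AE}(o,i+9)$, and that $\eta_{AB}(o)\leq i+1$ by \eqref{eq:lip}.

We have $\eta_{BE}(o)\leq i+4$. Otherwise $\omega_{BE}(o,i+5)$ and $\omega_{AE}(o,i+5)$ are both $(i+5)$--flat, and they overlap along the leg of $E$. By Lemma~\ref{lem:overlap}, $\omega_{AB}(o,i+2)$ would then be $(i+2)$--flat.

Let $s''$ lie on the leg of $E$ at distance $x_i$ from $o$. Then $\omega_{BE}(s'',i)\subset\omega'$. Together with \eqref{eq:lip}, this gives $i\leq\eta_{BE}(s'')\leq i+5$. Now apply Lemma~\ref{lem:overlap} to $\omega$ and $\omega'$, and then to $\omega'$ and $\omega_{BE}(s'',\eta_{BE}(s''))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:handlebody}]
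Far along the ray of $A=(p,j)$ we have $\eta_{AB}=j$, and the constant path at $p$ is a witness. So $A,B\in\mathcal L(A,B)$. By \eqref{eq:lip} and Lemma~\ref{lem:overlap}, adjacent vertices of $\ell_{AB}$ have anchors at bounded distance. Thus a bounded neighbourhood of $\mathcal L(A,B)$ is connected.

Suppose that $A,B$ are adjacent, and let $j$ be the smaller of their levels. Then all segments of $\ell_{AB}$ are $j$--flat, and $\ell_{AB}\cap T$ has length at most $2x_j$. So $\eta_{AB}$ takes values in $\{j,j+1\}$. Each window overlaps, in length at least $x_j$, one that reaches into a ray, and the witnesses of the latter pass through the point of $A$ or of $B$. By Lemma~\ref{lem:overlap}, $\mathcal L(A,B)$ has bounded diameter.

We use Bowditch's criterion \cite[Prop 3.1]{Bo2}. Suppose that each pair of vertices of a graph lies in a chosen connected subgraph, that these subgraphs form $h$--slim triangles, and that they have diameter at most $h$ for equal or adjacent vertices. Then the graph is hyperbolic, and the subgraphs are Hausdorff close to geodesics, with constants depending only on $h$. By Lemma~\ref{lem:slim} this applies with a universal $h$.

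It remains to estimate $\eta=\eta_{AB}$ for the endpoints $A,B$ of $\gamma$. In (a), the horizontal segment witnesses that some window of radius $x_l$ is $l$--flat. So $\eta\geq l$ somewhere. In (b), an $(l+1)$--flat window of radius $x_{l+1}$ would lie in $\sigma$. By Lemma~\ref{lem:runs} it would carry a horizontal segment of width $x_l$. So $\eta\leq l$ everywhere.
\end{proof}

\section{Heegaard graphs are hyperbolic}
\label{sec:glue}

Let $\X$ be the cover of $Y$ corresponding to the kernel of $\pi_1Y\to G$. Both $\X_V$ and $\X_W$ map to it.

\begin{rem}
\label{rem:middle}
Consider a loop in $Y$ of length at most $K$ that avoids levels $0$ and $N$. Its image in $S$ has height at most $Ky_1<n$ and width at most $Kx_{N-1}<n$. By Lemma~\ref{lem:min}, if it is trivial in $V$ or in $W$, then it is trivial in $S$.
\end{rem}

\begin{prop}
\label{prop:glue}
There are universal $\delta,\lambda$ such that if $K,N\geq\lambda$, then $\X$ is $\delta$--hyperbolic. Moreover, a loop in $\X$ of length at most $N/\lambda$ through a vertex of level at most $2N/3$ lifts to a loop in $\X_V$.
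\end{prop}

We need Gromov's local-to-global principle \cite[6.8.M]{Gr}, in the following form (see \cite[Thm 60]{Ol}). For each $\rho$ there are $\alpha$ and $\beta$ with this property. Let $D$ be a van Kampen diagram with faces of perimeter at most $\rho$. Suppose that each subdisc of $D$ with at most $\alpha$ faces has area at most its perimeter. Then the area of $D$ is at most $\beta$ times its perimeter.

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
By Proposition~\ref{prop:handlebody} and \cite[III.H.2.7]{BH}, there is a universal $\rho$ such that each loop of length $k$ in $\X_V$ or $\X_W$ is filled by at most $k$ loops of length at most $\rho$. Form a complex $Y^2$ by attaching a $2$--cell along each loop of $Y$ of length at most $\rho$ that lifts to a loop in $\X_V$ or in $\X_W$. Take $\lambda\geq\rho$. By Remark~\ref{rem:middle}, a cell avoiding level $N$ lifts to $\X_V$, and a cell avoiding level $0$ lifts to $\X_W$.

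We check that $\pi_1Y^2\to G$ is injective. Extend an edge of $Y$ at both ends to level $1$, and close it up by a path in level $1$ that is homotopic to it in $S$. The resulting loop lifts to $\X_V$ or $\X_W$, so it is trivial in $Y^2$. Hence every loop is homotopic in $Y^2$ into level $1$. A loop in level $1$ that is trivial in $G$ is a product of loops in level $1$ that are trivial in $V$ or in $W$. Each of these is trivial in $Y^2$. Thus $\X$ is the $1$--skeleton of the universal cover of $Y^2$.

Let $D$ be a least area diagram in $Y^2$ for a loop of $\X$. The levels in a subdisc with at most $\alpha$ faces differ by at most $\rho\alpha$. If $\lambda>\rho\alpha$, the subdisc avoids level $0$ or level $N$, and so lifts to $\X_W$ or $\X_V$. By minimality, its area is at most its perimeter. The local-to-global principle now gives a linear isoperimetric inequality with universal constants. So $\X$ is uniformly hyperbolic \cite[III.H.2.9]{BH}.

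Finally, if the loop has length $k$, the levels in $D$ differ by at most $(1+\rho\beta)k$. For $\lambda>3(1+\rho\beta)$, a loop as in the statement therefore bounds a diagram avoiding level $N$. This diagram lifts to $\X_V$.
\end{proof}

\section{Subgroups of small rank are free}
\label{sec:free}

Let $\delta\geq1$ be an integer that works in Propositions~\ref{prop:handlebody} and~\ref{prop:glue}, and take $\lambda$ to be an integer. Given $1\leq r<g$, put
$$R=100\delta,\quad Z=12(51r+7R),\quad K=1000g+20R+\lambda,\quad N=3(8r+1)(Z+1)+60R\lambda.$$
Our standing assumption $d\geq120N\log_2K$ then follows from $d\geq Cr^2\log g$ for a universal $C$. As these quantities increase with $r$, it suffices to consider a subgroup $H<G$ of rank exactly $r$.

A \emph{carrier} is a finite connected graph $X$ with first Betti number $r$, together with a combinatorial map $X\to Y$, such that the image of $\pi_1X$ in $G$ is conjugate to $H$. Fix a carrier with the fewest edges. It has no vertices of valence $1$. Its \emph{nodes} are the vertices of valence at least $3$, or one chosen vertex if $r=1$. There are at most $2r$ nodes, and they cut $X$ into at most $3r$ \emph{arcs}. By minimality, each arc lifts to a geodesic in $\X$.

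Consider the levels of the nodes, and the largest and smallest level on each arc. These are at most $8r$ numbers, so some interval $[h,h+Z]\subset[N/3,2N/3]$, with $h$ an integer, contains none of them. Call an arc \emph{long} if it has levels both below and above this interval. Removing the interiors of the long arcs leaves \emph{pieces}. Each piece is \emph{low}, with all levels below $h$, or \emph{high}, with all levels above $h+Z$. We state the next two lemmas for low pieces, and use them for high ones by symmetry.

\begin{lemma}
\label{lem:piece}
Let $P$ be a low piece, and map its universal cover $\tilde P$ to $\X$. Then $\pi_1P\to G$ is injective. A geodesic of $\X$ between two nodes of $\tilde P$ has all levels at most $h+Z/12$.
\end{lemma}

\begin{proof}
The group $\pi_1P$ is a free factor of $\pi_1X$. If $\pi_1P\to F$ were not injective, its image would be free of smaller rank, and $H$ would have rank less than $r$. So $\pi_1P$ is a subgroup of $F$ of rank at most $r$.

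Lift $\tilde P$ to $\X_V$. Its arcs are geodesics with levels below $h$. By Proposition~\ref{prop:handlebody}(a), the segments of $T$ joining the circles of their endpoints carry no horizontal segment of width $x_{h+\delta+1}$. By Proposition~\ref{prop:escape}, the union of these segments carries none of width $x_{h+\delta+1+51r}$. By Proposition~\ref{prop:handlebody}(b), a geodesic $\gamma$ of $\X_V$ between nodes of $\tilde P$ has levels at most $h+51r+2\delta+1$.

By Proposition~\ref{prop:glue}, the image of $\gamma$ in $\X$ is a $10\delta$--local geodesic. It is therefore within Hausdorff distance $3\delta$ of a geodesic with the same endpoints, and it is not closed unless $\gamma$ is constant \cite[III.H.1.13--14]{BH}. Since $F$ acts freely on the vertices of $\X_V$, both assertions follow.
\end{proof}

Follow a long arc from one of its ends. Its \emph{mark} is the first vertex of level $h+Z/3$ if this end lies in a low piece, and the first vertex of level $h+2Z/3$ otherwise. The part of the arc before the mark is the \emph{tail} at this end. Tails have length at least $Z/3$. The two tails of an arc are disjoint, and their marks are at least $Z/3$ apart.

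\begin{lemma}
\label{lem:tails}
Let $t,t'$ be distinct tails in the universal cover of $X$ issuing from the same lift $\tilde P$ of a low piece. Then in $\X$ the mark $q$ of $t$ is at distance greater than $R$ from $t'$.
\end{lemma}

\begin{proof}
Suppose that $q$ is within $R$ of $q'\in t'$. If $t,t'$ project to different tails in $X$, delete the first tail and join $q$ to $q'$ by a path of length at most $R$. Up to homotopy in $M$, this slides the start of $t$ through $P$ and along $t'$. We obtain a carrier with fewer edges, a contradiction.

So $t'=ft$ for some nontrivial $f\in\pi_1P$, and $q'=fq''$ with $q''\in t$. Suppose that $|q'',q|>R$. Replace the part of $t$ between $q''$ and $q$ by a path of length at most $R$ from $q''$ to $f^{-1}q$. This slides the start of $t$ around a loop in $P$, and again gives a carrier with fewer edges. Hence $|q,fq|\leq2R$.

Let $o$ be the node at which $t$ starts. Let $t_0$ be the part of $t$ from its last vertex of level $h+Z/6$ to $q$. By Lemma~\ref{lem:piece}, each vertex $z\in t_0$ is at distance greater than $2\delta$ from a geodesic $[o,fo]$. In the quadrilateral $o,q,fq,fo$ it is therefore within $2\delta$ of $ft$ or of $[q,fq]$. In both cases $|z,fz|\leq7R$.

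Project a geodesic from $z$ to $fz$ to a loop $c_z$ in $S$. It is essential, since $f$ is nontrivial in $G$. For adjacent $z,z'\in t_0$, the two geodesics and the edges $zz'$ and $f(zz')$ form a loop in $\X$ of length at most $20R$. By Proposition~\ref{prop:glue} and Remark~\ref{rem:middle}, this loop is trivial in $S$. So all the loops $c_z$ are freely homotopic.

Put $l=h+Z/4$, and recall that $Z/12\geq7R$. At the first vertex of $t_0$, the geodesic defining $c_z$ has levels at most $l$, so $c_z$ has width at most $7Rx_l$. At $q$ it has levels at least $l$, so $c_q$ has height at most $7Ry_l$. This contradicts Proposition~\ref{prop:scales}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
We show that $\pi_1X\to G$ is injective. Consider a nontrivial cyclically reduced loop in $X$. If it lies in a piece, it is nontrivial in $G$ by Lemma~\ref{lem:piece}. Otherwise its bi-infinite lift to $\X$ runs through a sequence of long arcs $e_k$, joined by paths in lifted pieces. Let $q_k^-,q_k^+$ be the marks of $e_k$ in their order along the lift. By Lemma~\ref{lem:tails}, consecutive terms of the sequence
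$$\ldots,\ q_k^-,\ q_k^+,\ q_{k+1}^-,\ q_{k+1}^+,\ \ldots$$
are at distance greater than $R$.

Let $o$ be the last vertex of $e_k$, and $o'$ the first vertex of $e_{k+1}$. Consider the geodesic quadrilateral $q_k^-,o,o',q_{k+1}^-$, with two sides along $e_k$ and $e_{k+1}$. The mark $q_k^+$ lies on the first side. It is at distance greater than $2\delta$ from $[o,o']$ by Lemma~\ref{lem:piece}, and from $[o',q_{k+1}^-]$ by Lemma~\ref{lem:tails}. So it is within $2\delta$ of $[q_k^-,q_{k+1}^-]$. The same argument applies at the marks $q_k^-$.

Thus the Gromov product at each term of the sequence, between its two neighbours, is at most $2\delta$. Since $R=100\delta$, the sequence is unbounded \cite[Ch 5]{GH}. Hence the loop is nontrivial in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The splitting gives $g$ generators of $\pi_1M$. If $g-1$ generators sufficed, then $\pi_1M$ would be free by Theorem~\ref{thm:free}. But $d\geq3$, so $M$ is hyperbolic by \cite{He} and Perelman's geometrisation theorem. In particular $H_3(\pi_1M)\neq0$, and $\pi_1M$ is not free.
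\end{proof}

\end{document}
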